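\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cdet}{\mathrm{Cdet}}
\newcommand{\cperm}{\mathrm{Cperm}}
\newcommand{\mdet}{\mathrm{Mdet}}
\newcommand{\sdet}{\mathrm{sdet}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{On the Circuit Complexity of the Determinant\\ over a Fixed Noncommutative Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

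\begin{document}

\maketitle

\begin{abstract}
  We study arithmetic circuits for the $n\times n$ Cayley determinant
  that are required to be correct only over one \emph{fixed} algebra,
  and may therefore exploit all of its identities. We prove the
  following over every infinite field.
  \begin{itemize}
  \item Over the algebra of $3\times 3$ upper triangular matrices,
    every circuit for the determinant has size $2^{\Omega(n)}$, even
    if it uses arbitrary elements of the algebra as constants.
  \item The order $3$ is optimal: over $2\times 2$ upper triangular
    matrices the determinant has circuits of polynomial size.
  \item We determine exactly which finite-dimensional algebras admit
    circuits of polynomial size, and in characteristic zero we do this
    for all unital associative algebras. There are three obstructions:
    $3\times3$ upper triangular matrices, $2\times 2$ matrices, and
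    the Grassmann algebra. For the last two our lower bound is
    superpolynomial but not exponential.
  \end{itemize}
  The lower bounds are unconditional. They use the recent
  \emph{Euclidean pricing theorem} for tensors.
\end{abstract}

\section{Introduction}

Nisan \cite{N91} proved that algebraic branching programs for the
determinant have exponential size when the variables do not commute.
Chien and Sinclair \cite{CS07} showed that this does not require the
full freedom of the free algebra. In characteristic zero, the bound
persists for programs that need only be correct on $2\times 2$
matrices. Neither argument applies to circuits.

Arvind and Srinivasan \cite{AS09} gave the first evidence that the
determinant is hard for circuits too. They showed that a small
noncommutative circuit for the $2n\times 2n$ Cayley determinant yields
one for the $n\times n$ permanent. They also reduced the permanent to
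evaluating this determinant on matrix entries of order $O(n^2)$, and
asked what happens for entries of constant order.

The two halves of their result have since been strengthened
separately. For \emph{algorithms}, Chien, Harsha, Sinclair and
Srinivasan \cite{CHSS11} proved hardness over $2\times 2$ matrices, and
gave a polynomial-time algorithm over upper triangular matrices of any
fixed order. Bl\"aser \cite{Bl15} then obtained a dichotomy for
finite-dimensional algebras over perfect fields: the problem is hard
for a counting class if the quotient by the radical is noncommutative,
and is in polynomial time otherwise. Gentry \cite{G14} gave a short
proof of hardness. For \emph{circuits}, Raz \cite{R26} recently proved
an unconditional $2^{\Omega(n)}$ lower bound over the free algebra,
using the Euclidean pricing theorem of OpenAI \cite{OAI26a,OAI26b}. He
also reports independent exponential lower bounds for noncommutative
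circuits by Liu and by Sra.

A lower bound over the free algebra transfers to $k\times k$ matrices
when $k>n/2$, since these satisfy no identity of degree $n$. Over a
fixed algebra the situation is different. Identities allow a circuit
to rearrange its variables, so a gate no longer corresponds to an
interval of the rows. We show that the exponential bound survives in a
six-dimensional algebra, and we find the exact boundary of polynomial
size.

\subsection*{Our results}

Let $\F$ be an infinite field. We write $M_k$ for the $k\times k$
matrices and $U_k$ for the upper triangular ones.

\begin{enumerate}
\item Every circuit that computes the $n\times n$ Cayley determinant
  over $U_3(\F)$ has size $2^{\Omega(n)}$, even with constants from
  $U_3(\F)$ (Theorem~\ref{thm_u3}). The same holds for the Cayley
  permanent, the Moore determinant and, in characteristic zero, the
  symmetrized determinant (Theorem~\ref{thm_other}). For circuits with
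  scalar constants, this gives the bound $2^{\Omega(n)}$ over
  $M_k(\F)$ for every $k\geq 3$, and over a Clifford algebra of
  dimension $16$.

  There is no conflict with the algorithm of \cite{CHSS11}. That
  algorithm reads the individual entries of the triangular matrices,
  whereas a circuit uses only the ring operations.

\item Over $U_2(\F)$ the Cayley determinant has circuits of polynomial
  size. More generally, a finite-dimensional algebra admits such
  circuits if and only if, over the algebraic closure of $\F$, it
  contains neither $U_3$ nor $M_2$ (Theorem~\ref{thm_fd}). This is an
  unconditional counterpart for circuits of Bl\"aser's dichotomy, with
  a different boundary.

\item In characteristic zero, an arbitrary unital algebra admits
  circuits of polynomial size if and only if each of $U_3$, $M_2$ and
  the Grassmann algebra violates one of its identities
  (Theorem~\ref{thm_all}).
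\end{enumerate}

For $M_2$ and the Grassmann algebra we prove only the lower bound
$n^{(\log n)^{1/2-o(1)}}$. This part is a reduction to a commutative
lower bound of the kind established in \cite{OAI26b}. The main new
ingredients are the exponential bound for $U_3$ and the construction of
small circuits in all the remaining cases.

\section{Preliminaries}\label{sec_prelim}

Throughout, $\F$ is an infinite field, $\K$ is its algebraic closure,
and logarithms are to base $2$. Algebras are associative, nonzero and
unital unless we say otherwise. We say that $B$ \emph{contains} $B'$ if
it has a subalgebra isomorphic to $B'$, possibly with a different unit
element. Constants in asymptotic notation may depend on the algebra.

\subsection{Noncommutative determinants and algebras}

The \emph{Cayley determinant} is
\[
\cdet_n=\sum_{\sigma\in S_n}\sgn(\sigma)\,
x_{1,\sigma(1)}x_{2,\sigma(2)}\cdots x_{n,\sigma(n)},
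\]
and $\cperm_n$ is the same sum without signs. In characteristic zero,
the \emph{symmetrized determinant} $\sdet_n$ replaces each of these
words by the average of its $n!$ rearrangements. The \emph{Moore
  determinant} $\mdet_n$ orders each word by the cycles of $\sigma$.
Each cycle is traversed starting from its least index, and the cycles
are listed in decreasing order of their least indices.

An \emph{identity} of an algebra $A$ is a noncommutative polynomial
over $\F$ that vanishes under all substitutions from $A$. The
identities form an ideal $\Id(A)$. They have no constant term, so they
also hold in every algebra that $A$ contains. The \emph{Grassmann
  algebra} $\Lambda$ is generated by $\theta_1,\theta_2,\ldots$ subject
to $\theta_i^2=0$ and $\theta_i\theta_j=-\theta_j\theta_i$.

\begin{lemma}\label{lem_structure}
  Let $B$ be a finite-dimensional $\K$-algebra with radical $J$.
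  \begin{enumerate}
  \item $B$ contains $M_2(\K)$ if and only if $B/J$ is noncommutative.
    In that case $B$ maps onto $M_k(\K)$ for some $k\geq2$.
  \item Suppose $B/J$ is commutative. Then there are orthogonal
    idempotents $e_1,\ldots,e_m$ with sum $1$ such that
    $B=\K e_1\oplus\cdots\oplus\K e_m\oplus J$ as a vector space. If
    $B$ contains $U_3(\K)$, they can be chosen with
    $e_1Be_2Be_3\neq0$. If it does not, then $e_iBe_jBe_k=0$ for all
    pairwise distinct $i,j,k$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first part follows from the Wedderburn--Malcev theorem, since a
  simple subalgebra meets $J$ trivially. In the second part, any
  complete system of primitive orthogonal idempotents gives the stated
  decomposition. If $B$ contains $U_3(\K)$, choose a system refining
  the three diagonal matrix units of this copy, and number it
  suitably. Conversely, if $i,j,k$ are distinct, $u\in e_iBe_j$,
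  $v\in e_jBe_k$ and $uv\neq0$, then $e_i,e_j,e_k,u,v,uv$ span a copy
  of $U_3(\K)$.
\end{proof}

\subsection{Models of computation}

A \emph{circuit} has leaves labelled by variables or by elements of
$\F$, and sum and product gates with two ordered inputs. Its
\emph{size} is the number of gates, including leaves. An
\emph{$A$-circuit} may also have leaves labelled by elements of the
algebra $A$. Either kind \emph{computes $\cdet_n$ over $A$} if its
output is $\cdet_n(W)$ for every $W\in A^{n\times n}$.

We use two simple facts. First, if $\Id(A)\subseteq\Id(B)$, then a
circuit that computes $\cdet_n$ over $A$ also computes it over $B$.
Second, suppose $A$ is finite-dimensional. Correctness of an
$A$-circuit is then a system of polynomial equations in the coordinates
of the inputs. As $\F$ is infinite, the circuit remains correct over
$A\otimes\cP$ for every commutative $\F$-algebra $\cP$. In particular
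we may extend scalars to $\K$ and use indeterminates as coordinates.

Branching programs occur here only for \emph{commutative} polynomials.
An \emph{ABP} is a directed acyclic graph with a source and a sink,
whose edges are labelled by variables or scalars. It computes the sum,
over all source--sink paths, of the product of the labels. Its size is
the number of edges. The commutative determinant has ABPs of polynomial
size over every field \cite{MV97}.

\section{Euclidean Prices}\label{sec_price}

A \emph{placed tensor} is a tensor over a field together with a point
of $\real^D$, called a \emph{site}, for each of its indices. Several
indices may share a site. A \emph{wire} of dimension $q$ is the
$q\times q$ identity matrix, viewed as a tensor with two indices. For a
finite set $\Sigma\subseteq\real^D$, put
$\delta(\Sigma)=\sqrt{2\pi}\;\mathbb{E}\max_{y\in\Sigma}\br{g,y}$,
where $g$ is a standard Gaussian vector. We quote the following theorem
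from \cite[Theorem~1.1]{OAI26a} and \cite[Theorem~3.1]{OAI26b}, in the
formulation of \cite[Section~4.3, Theorem~2]{R26}.

\begin{theorem}[Euclidean pricing]\label{thm_price}
  For every field and every $D\geq1$ there is a function $\pr$ from
  placed tensors to $\real_{\geq0}\cup\{-\infty\}$, equal to $-\infty$
  only on zero tensors, with the following properties.
  \begin{enumerate}
  \item $\pr(T\otimes T')=\pr(T)+\pr(T')$, where $T$ and $T'$ have
    disjoint indices and keep their sites.
  \item Applying a linear map to the joint space of the indices at one
    site does not increase $\pr$. A site whose space is
    one-dimensional can be omitted without changing $\pr$.
  \item A wire of dimension $q$ between distinct sites $y,y'$ has
    price $\|y-y'\|\log q$.
  \item If $T_1,\ldots,T_t$ have the same format and placement, with
    set of sites $\Sigma$, then
    $\pr(T_1+\cdots+T_t)\leq\max_i\pr(T_i)+\delta(\Sigma)\log t$.
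  \end{enumerate}
\end{theorem}

If $\Sigma$ consists of $\kappa$ unit vectors, the usual bound
$\sqrt{2\ln\kappa}$ on the expected maximum of $\kappa$ standard
Gaussians gives $\delta(\Sigma)\leq3\sqrt{\log\kappa}$.

\begin{definition}
  Let $\Gamma$ be a loopless multigraph with vertex set $V$ and edge
  set $E$, and let $q\geq 2$. A \emph{leg} is a pair of a vertex and an
  incident edge. Each vertex $v$ has a \emph{block} of commuting
  variables $x_{v,\alpha}$, one for each labelling $\alpha$ of its legs
  by elements of $[q]$. The \emph{graph polynomial} is
  \[
  T_\Gamma=\sum_{a\in[q]^E}\ \prod_{v\in V}x_{v,a|_v},
  \]
  where $a|_v$ lists the labels of the edges at $v$.
\end{definition}

For a polynomial $f$ and $S\subseteq V$, let $f_S$ be the part of $f$
formed by the monomials that have exactly one variable from each block
in $S$ and no other variables. We call $f$ \emph{multilinear on $S$} if
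$f=f_S$. Note that
\begin{equation}\label{eq_parts}
(fg)_S=\sum_{S'\subseteq S}f_{S'}\,g_{S\setminus S'}.
\end{equation}
A polynomial that is multilinear on $V$ has \emph{rank at most $r$
  across $S$} if it is a sum of at most $r$ products $fg$, with $f$
multilinear on $S$ and $g$ multilinear on $V\setminus S$.

The next lemma is the only place where we use
Theorem~\ref{thm_price}. Its proof adapts the wire construction of
\cite[Lemma~5.2]{R26}, which is credited there to \cite{OAI26b}. It is
important for us that different legs of one vertex may have different
sites.

\begin{lemma}\label{lem_hub}
  Place each leg of $\Gamma$ at a unit vector, so that the two legs of
  every edge are at opposite vectors. Let $\kappa$ be the number of
  distinct sites. For $S\subseteq V$, let $\sigma(S)$ be the sum of the
  sites of all legs of vertices in $S$. Suppose
  $T_\Gamma=\sum_{S\in\cS}T_S$, where for each $S\in\cS$ the polynomial
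  $T_S$ has rank at most $r$ across $S$ and
  $\|\sigma(S)\|\geq\beta>0$. Then
  \[
  \log r\ \geq\ \frac{\beta}{2}\log q-\frac{6|E|}{\beta}\sqrt{\log\kappa}\,\log|\cS|.
  \]
\end{lemma}

\begin{proof}
  A polynomial that is multilinear on $V$ is a tensor with one index
  for each leg. In this way $T_\Gamma$ is a tensor product of $|E|$
  wires of length $2$, so $\pr(T_\Gamma)=2|E|\log q$.

  Put $\varepsilon=\beta/(2|E|)$. Only edges leaving $S$ contribute to
  $\sigma(S)$, so $\beta\leq|E|$ and $\varepsilon\leq1/2$. Fix
  $S\in\cS$, and let $u=\varepsilon\,\sigma(S)/\|\sigma(S)\|$. Consider
  the tensor product of the following wires:
  \begin{itemize}
  \item for each leg of a vertex in $S$, a wire of dimension $q$ from
    its site to $u$;
  \item for each other leg, a wire of dimension $q$ from its site to
    $0$;
  \item one wire of dimension $r$ from $u$ to $0$.
  \end{itemize}
  Write $T_S=\sum_{t=1}^r f_tg_t$. The indices at $u$ are a labelling
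  $\alpha$ of the legs in $S$ and a number $t\in[r]$. Apply there the
  linear functional that sends $(\alpha,t)$ to the coefficient of $f_t$
  at $\alpha$. Do the same at $0$ with the $g_t$. The result is $T_S$,
  so $\pr(T_S)$ is at most the total price of the wires.

  For a unit vector $y$ we have
  $\|y-u\|=(1-2\br{y,u}+\varepsilon^2)^{1/2}\leq1-\br{y,u}+\varepsilon^2/2$.
  Summing over the legs gives
  \[
  \pr(T_S)\leq(2|E|-\varepsilon\beta+|E|\varepsilon^2)\log q+\varepsilon\log r
  =\Bigl(2|E|-\frac{\varepsilon\beta}{2}\Bigr)\log q+\varepsilon\log r.
  \]
  The last property in Theorem~\ref{thm_price} now gives
  $\frac{\varepsilon\beta}{2}\log q\leq\varepsilon\log r+3\sqrt{\log\kappa}\,\log|\cS|$.
  Divide by $\varepsilon$.
\end{proof}

\section{The Cayley determinant over triangular matrices}\label{sec_u3}

We show that circuits over $U_3$ can produce only short sums of
products of a special kind, and that a simple determinant is not such a
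sum. Let $X,Y,Z$ be disjoint sets of commuting variables.

\begin{definition}
  A polynomial in $\K[X,Y,Z]$ is \emph{split} if it equals
  $f(X,Y)\,g(Y,Z)\,h(X,Z)$ for some polynomials $f,g,h$.
\end{definition}

The degrees and the complexity of the three factors are unrestricted.
A product of split polynomials is split.

Fix $q=2^{412}$; we make no attempt to optimize constants. For
$d\geq1$ take $X=\{x_{k,i}\}$, $Y=\{y_{k,i,j}\}$ and $Z=\{z_{k,j}\}$,
where $k\in[d]$ and $i,j\in[q]$, and put
\[
\Phi_d=\prod_{k=1}^d\ \sum_{i,j=1}^q x_{k,i}\,y_{k,i,j}\,z_{k,j}.
\]

\begin{lemma}\label{lem_split}
  If $\Phi_d$ is a sum of $N$ split polynomials, then $N\geq2^{d-1}$.
\end{lemma}

\begin{proof}
  We have $\Phi_d=T_\Gamma$, where $\Gamma$ consists of $d$ disjoint
  paths $x_k-y_k-z_k$. Place the legs in the plane as follows. On the
  edge $x_ky_k$, put the leg of $x_k$ at $(1,0)$ and that of $y_k$ at
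  $(-1,0)$. On the edge $y_kz_k$, put the leg of $y_k$ at $(0,1)$ and
  that of $z_k$ at $(0,-1)$. If $S$ has $n_x,n_y,n_z$ vertices of the
  three kinds, then
  \[
  \sigma(S)=(n_x-n_y,\ n_y-n_z).
  \]
  Let $\cS$ consist of the sets with $n_y\geq d/2$ for which $n_x=0$ or
  $n_z=0$. Then $\|\sigma(S)\|\geq d/2$ for all $S\in\cS$.

  Suppose $\Phi_d=\sum_{t=1}^Nf_t(X,Y)g_t(Y,Z)h_t(X,Z)$. By
  \eqref{eq_parts},
  \[
  \Phi_d=\sum_{t=1}^N\ \sum_{V=S_1\sqcup S_2\sqcup S_3}
  (f_t)_{S_1}(g_t)_{S_2}(h_t)_{S_3}.
  \]
  In a nonzero term, $S_1$ has no $z$-vertex, $S_2$ has no $x$-vertex,
  and $S_3$ has no $y$-vertex. Thus one of $S_1,S_2$ contains at least
  half of the $y$-vertices, and so belongs to $\cS$. Assign the term to
  that set, breaking ties in favour of $S_1$. Each term assigned to $S$
  has one of the $2N$ polynomials $(f_t)_S,(g_t)_S$ as its factor on
  $S$. The sum of these terms therefore has rank at most $2N$ across
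  $S$.

  Apply Lemma~\ref{lem_hub} with $|E|=2d$, $\beta=d/2$, $\kappa=4$ and
  $|\cS|\leq2^{3d}$. It gives
  $\log(2N)\geq103d-72\sqrt2\,d\geq d$.
\end{proof}

For the rest of this section, $B$ is a finite-dimensional $\K$-algebra
that contains $U_3(\K)$ and has commutative quotient $B/J$ by its
radical. The main example is $U_3(\K)$ itself. Take $e_1,\ldots,e_m$
as in Lemma~\ref{lem_structure}, and choose $u\in e_1Be_2$ and
$v\in e_2Be_3$ with $uv\neq0$. Note that $u,v\in J$. Fix $c$ with
$J^c=0$. Call an element of $B\otimes\K[X,Y,Z]$ \emph{admissible} if it
lies in $B$, or has one of the forms $xe_1$, $ye_2$, $ze_3$ with
$x\in X$, $y\in Y$, $z\in Z$.

\begin{lemma}\label{lem_circuit}
  Suppose a $B$-circuit of size $s$ outputs $\Phi_d\cdot uv$ on
  admissible inputs. Then $(m^2s)^{2^{c-1}}\geq2^{d-1}$.
\end{lemma}

\begin{proof}
  Let $\cP=\K[X,Y,Z]$. Put $\cP_1=\K[X]$, $\cP_2=\K[Y]$, $\cP_3=\K[Z]$,
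  and $\cP_i=\K$ for $i>3$. Write the value of a gate $g$ as
  \[
  \sum_i\lambda_i(g)e_i+\rho(g),\qquad
  \lambda_i(g)\in\cP,\quad\rho(g)\in J\otimes\cP.
  \]
  Each $\lambda_i$ respects sums and products, so admissibility gives
  $\lambda_i(g)\in\cP_i$. At a product gate $g=g'g''$,
  \[
  e_i\rho(g)e_j=\lambda_i(g')\,e_i\rho(g'')e_j+\lambda_j(g'')\,e_i\rho(g')e_j
  +e_i\rho(g')\rho(g'')e_j.
  \]
  Define $\tau(h)=\rho(h)\in J$ at a leaf, $\tau(h)=0$ at a sum gate,
  and $\tau(h)=\rho(h')\rho(h'')$ at a product gate $h=h'h''$.
  Induction along the circuit gives, for every gate $g$,
  \begin{equation}\label{eq_unroll}
  \rho(g)=\sum_{i,j=1}^m\ \sum_{\text{gates }h}\gamma^{ij}_{g,h}\;e_i\tau(h)e_j,
  \end{equation}
  where $\gamma^{ij}_{g,h}$ lies in the ring generated by $\cP_i$ and
  $\cP_j$. In particular, every $\gamma^{ij}_{g,h}$ is split.

  By a \emph{term} we mean a split polynomial times an element of $J$.
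  We claim that every $\rho(g)$ is a sum of at most
  $N_k=(m^2s)^{2^k-1}$ terms modulo $J^{k+1}\otimes\cP$. This is clear
  for $k=0$. If it holds for $k$, then every $\tau(h)$ is a sum of at
  most $N_k^2$ terms modulo $J^{k+2}\otimes\cP$. By \eqref{eq_unroll},
  the claim holds for $k+1$ with $m^2sN_k^2=N_{k+1}$ terms.

  Take $k=c-1$. The output lies in $J\otimes\cP$, so $\Phi_d\cdot uv$
  is a sum of at most $N_{c-1}$ terms. Apply a linear functional on $B$
  that sends $uv$ to $1$. This writes $\Phi_d$ as a sum of at most
  $N_{c-1}$ split polynomials, and Lemma~\ref{lem_split} applies.
\end{proof}

\begin{theorem}\label{thm_u3}
  Every $B$-circuit that computes $\cdet_n$ over $B$ has size
  $2^{\Omega(n)}$. In particular, every $U_3(\F)$-circuit that computes
  $\cdet_n$ over $U_3(\F)$ has size $2^{\Omega(n)}$.
\end{theorem}

\begin{proof}
  Let $d=\lfloor(n-2)/(2q+1)\rfloor$. For $k\in[d]$, let $\mathbf x_k$
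  and $\mathbf z_k$ be the column vectors $(x_{k,i})_i$ and
  $(z_{k,j})_j$, and let $\mathbf Y_k=(y_{k,i,j})_{i,j}$. Consider the
  matrix
  \[
  \begin{pmatrix}0&\mathbf x_k^{\mathsf T}&0\\0&I_q&\mathbf Y_k\\ \mathbf z_k&0&I_q\end{pmatrix}
  \]
  of order $2q+1$. Every permutation that contributes to its
  determinant consists of one $3$-cycle through the first index and
  fixed points. So its determinant and its permanent both equal
  $\mathbf x_k^{\mathsf T}\mathbf Y_k\mathbf z_k$. Call its three
  groups of indices the $X$-, $Y$- and $Z$-indices.

  Let $(a_{ij})$ be the direct sum of these $d$ matrices and an
  identity matrix, of total order $n$. The identity part has at least
  two indices. Permute rows and columns simultaneously into the
  following order, and attach to each index $i$ the element
  $\xi_i\in B$ shown below it:
  \[
  \begin{array}{ccccc}
  X\text{-indices}&\text{one identity index}&Y\text{-indices}&\text{one identity index}&\text{all the rest}\\
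  e_1&u&e_2&v&e_3
  \end{array}
  \]
  The entries $W_{ij}=a_{ij}\xi_i$ are admissible, and
  \[
  \cdet_n(W)=\det(a_{ij})\,\xi_1\xi_2\cdots\xi_n=\Phi_d\cdot uv.
  \]
  Lemma~\ref{lem_circuit} gives $s=2^{\Omega(d)}=2^{\Omega(n)}$. For
  the last assertion, extend scalars from $\F$ to $\K$.
\end{proof}

\section{The symmetrized and Moore determinants}

We keep the notation of the previous section.

\begin{theorem}\label{thm_other}
  Theorem~\ref{thm_u3} also holds for $\cperm_n$, for $\mdet_n$, and,
  in characteristic zero, for $\sdet_n$.
\end{theorem}

\begin{proof}
  For the matrix $W$ above, $\cperm_n(W)=\Phi_d\cdot uv$. Also,
  $\sdet_n(W)$ is $\Phi_d$ times the average of the $n!$ rearrangements
  of $\xi_1\cdots\xi_n$. A rearrangement equals $uv$ if it has the form
  $e_1\cdots e_1\,u\,e_2\cdots e_2\,v\,e_3\cdots e_3$, and is zero
  otherwise. So $\sdet_n(W)$ is a positive rational multiple of
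  $\Phi_d\cdot uv$, and Lemma~\ref{lem_circuit} applies after
  rescaling the output.

  For the Moore determinant we describe another matrix, as a weighted
  directed graph. Let $d=\lfloor(n-2)/(2q+3)\rfloor$. For each
  $k\in[d]$, take three \emph{leaders} $o^1_k,o^2_k,o^3_k$ and $2q$
  \emph{ordinary} vertices $p_{k,i},p'_{k,j}$, where $i,j\in[q]$. Write
  $p_{k,0}=p_{k,q+1}=o_k^1$ and $p'_{k,0}=p'_{k,q+1}=o^3_k$. The edges
  have three colours:
  \begin{itemize}
  \item $p_{k,i}\to p_{k,i+1}$ of weight $e_1$ for $0\leq i\leq q$, and
    $p_{k,i-1}\to p_{k,i+1}$ of weight $x_{k,i}e_1$ for $i\in[q]$;
  \item $o_k^2\to p_{k,i}$ and $p'_{k,j}\to o_k^2$ of weight $e_2$, and
    $p_{k,i}\to p'_{k,j}$ of weight $y_{k,i,j}e_2$, for $i,j\in[q]$;
  \item $p'_{k,j}\to p'_{k,j+1}$ of weight $e_3$ for $0\leq j\leq q$,
    and $p'_{k,j-1}\to p'_{k,j+1}$ of weight $z_{k,j}e_3$ for
    $j\in[q]$.
  \end{itemize}
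  Add two isolated loops of weights $u$ and $v$, and pad to $n$
  vertices with isolated loops of weight $e_3$. Number the vertices in
  the following decreasing order: ordinary vertices, the $o^1_k$, the
  loop $u$, the $o^2_k$, the loop $v$, the $o^3_k$, the padding.

  A cycle that uses two colours has weight zero. Apart from the
  isolated loops, a cycle of one colour passes through exactly one
  leader, which is its least vertex. So in a cycle cover of nonzero
  weight, the cycle through $o_k^2$ visits one $p_{k,i}$ and one
  $p'_{k,j}$. The cycles through $o_k^1$ and $o_k^3$ must skip exactly
  these two vertices, and the three cycles together contribute
  $x_{k,i}y_{k,i,j}z_{k,j}$. All these covers have the same number of  cycles, hence the same sign. By the choice of numbering, the Moore
  determinant is $\pm\Phi_d\cdot uv$. The entries are admissible, so
  Lemma~\ref{lem_circuit} applies again.
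\end{proof}

\section{The Cayley determinant over $2\times2$ matrices and the Grassmann algebra}

We now treat the other two obstructions. One construction handles
both: it embeds the graph polynomial of an expander in the determinant.
The commutative lower bound inside the proof is not a new result;
bounds of this type, and stronger ones, are due to the work discussed
in \cite[Section~1.1]{R26}. We derive it from Lemma~\ref{lem_hub}
because we need it in every characteristic and for polynomials of small
degree. Put
\[
\psi(n)=\frac{(\log n)^{1/2}}{(\log\log n)^{1/4}}.
\]

\begin{theorem}\label{thm_m2}
  For fixed $k\geq2$, every $M_k(\K)$-circuit that computes $\cdet_n$
  over $M_k(\K)$ has size $n^{\Omega(\psi(n))}$. If the characteristic
  is not $2$, the same bound holds for circuits that compute $\cdet_n$
  over $\Lambda$.
\end{theorem}

\begin{proof}
  Let $n$ be large. In this proof $q=\lfloor n^{1/4}\rfloor$, and $d$
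  is the largest even number with $1296\,d\sqrt{\log(3d)}\leq\log q$.
  Then $\sqrt d=\Theta(\psi(n))$ and $dq^3\leq n$.

  By \cite{MSS18} there is a $3$-regular bipartite multigraph $\Gamma$
  on a set $V$ of $d$ vertices whose second eigenvalue is at most
  $2\sqrt2$. Let $\cS=\{S\subseteq V: d/3\leq|S|\leq2d/3\}$. The number
  of edges leaving any $S\in\cS$ is at least
  $(3-2\sqrt2)|S|(d-|S|)/d\geq d/36$.

  Decompose $\Gamma$ into three perfect matchings. Two of them form
  disjoint cycles. Orient these, and let $\pi(v)$ be the successor of
  $v$. Write the edges of the third matching as $vv'$, with $v$ on the
  left side of the bipartition. The variables of a vertex $v$ are
  $x_{v,a,b,c}$, where $a,b,c\in[q]$ label its incoming, outgoing and
  matching edges respectively.

  \smallskip\noindent\emph{The embedding.} In the matrix case let
  $B=M_k(\K)$, and put $\xi_v=E_{12}$ and $\xi_{v'}=E_{21}$ for each
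  matching edge $vv'$. In the Grassmann case let the $\xi_v$,
  $v\in V$, be distinct generators of $\Lambda$, and let $B$ be the
  unital subalgebra they generate. In both cases $\dim B\leq2^d$ for
  large $n$.

  Index the rows and columns of a matrix $W$ by the tuples
  $(v,a,b,c)$. Order them first by the matching edge containing $v$,
  then by $c$, then with the left vertex before the right one, and then
  arbitrarily. Put $1$ on the diagonal. In row $(v,a,b,c)$, put
  $x_{v,a,b,c}\,\xi_v$ in every column of the form $(\pi(v),b,b',c')$.
  All other entries are zero. Pad $W$ to order $n$ with an identity
  block.

  A permutation contributes to the part of $\cdet_n(W)$ that is
  multilinear on $V$ only if it moves exactly one index
  $(v,a_v,b_v,c_v)$ for each $v$. It must then permute these indices as
  $\pi$ does, with $b_v=a_{\pi(v)}$, and its sign is $\sgn(\pi)$. In
  the product of the entries in row order, the matching edge $vv'$
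  contributes $\xi_v\xi_{v'}$ if $c_v\leq c_{v'}$, and $\xi_{v'}\xi_v$
  otherwise. Let $f$ be the $(1,1)$ entry of $\cdet_n(W)$ in the matrix
  case, and the coefficient of the product of all $d$ generators in the
  Grassmann case. Then
  \[
  f_V=\pm\sum\ \prod_{v\in V}x_{v,a_v,b_v,c_v}\prod_{vv'}\chi(c_v,c_{v'}),
  \]
  where the sum is over all labels with $b_v=a_{\pi(v)}$ for every $v$.
  Here $\chi(c,c')=1$ for $c\leq c'$. For $c>c'$, it is $0$ in the
  matrix case and $-1$ in the Grassmann case. The $q\times q$ matrix
  $\chi$ has determinant $1$ or $2^{q-1}$ respectively. Hence a linear
  substitution within the blocks of the left vertices turns $f_V$ into
  $T_\Gamma$.

  \smallskip\noindent\emph{The decomposition.} Run a circuit of size
  $s$ for $\cdet_n$ on $W$. Let $\mathcal G$ be the set of all
  coordinates of all gates in a basis of $B$, so that
  $|\mathcal G|\leq2^ds$. We use the standard balanced decomposition
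  (compare \cite{HWY11}). We claim that for $g\in\mathcal G$ and
  $U\subseteq V$ with $|U|\geq d/3$, the polynomial $g_U$ is a sum of
  products $g'_S\,h$, where $g'\in\mathcal G$, $S\in\cS$,
  $S\subseteq U$, and $h$ is multilinear on $U\setminus S$.

  The claim is trivial if $|U|\leq2d/3$. Otherwise, use induction along
  the circuit. At a leaf $g_U=0$, and sums preserve the claim. At a
  product gate, $g_U$ is a linear combination of products
  $g'_{U'}g''_{U\setminus U'}$ of parts of coordinates of its inputs.
  One of $U'$ and $U\setminus U'$ has size at least $d/3$, and we apply
  the induction hypothesis to that factor.

  Take $U=V$ and collect the terms with the same $S$ and $g'$.
  Substitutions within blocks do not increase ranks, so
  $T_\Gamma=\sum_{S\in\cS}T_S$, where $T_S$ has rank at most $2^ds$
  across $S$.

  \smallskip\noindent\emph{The bound.} Give each edge of $\Gamma$ its
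  own coordinate axis, and put its two legs at the two unit vectors on
  that axis. Then $\|\sigma(S)\|^2$ is the number of edges leaving $S$.
  Lemma~\ref{lem_hub}, with $|E|=3d/2$, $\beta=\sqrt d/6$, $\kappa=3d$
  and $|\cS|\leq2^d$, gives
  \[
  d+\log s\ \geq\ \frac{\sqrt d}{12}\log q-54\,d^{3/2}\sqrt{\log(3d)}
  \ \geq\ \frac{\sqrt d}{24}\log q.
  \]
  Since $d\leq\log q$ and $d\to\infty$, we get
  $\log s=\Omega(\psi(n)\log n)$.
\end{proof}

\section{Small circuits for the Cayley determinant}\label{sec_upper}

In this section we construct circuits when neither $M_2$ nor $U_3$ is
present.

\begin{theorem}\label{thm_upper}
  Let $B$ be a finite-dimensional algebra over an algebraically closed
  extension of $\F$ that contains neither $M_2$ nor $U_3$ over that
  field. Then $\cdet_n$ is computed over $B$ by circuits of size
  $n^{O(1)}$ with scalars in $\F$.
\end{theorem}

The idea is that a circuit can follow a commutative ABP in two copies
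of the variables, multiplying by one copy on the left and by the other
on the right. An identity of $B$ will let us reduce any number of
copies to two. Each error made along the way contains an additional
commutator, so the errors can be corrected in a bounded number of
rounds.

Let $N=n^2$, list the variables row by row as $x_1,\ldots,x_N$, and let
$\cR=\F\br{x_1,\ldots,x_N}$. In this section $\Id(B)$ is taken inside
$\cR$. Let $C$ be the ideal generated by the commutators
$[x_i,x_j]=x_ix_j-x_jx_i$, with $C^0=\cR$. Let $J$ be the radical of
$B$, and fix $c\geq1$ with $J^c=0$.

For $1\leq a<b\leq3$, let $\Delta^{ab}_j\in\cR\otimes\cR\otimes\cR$ be
$x_j$ in factor $b$ minus $x_j$ in factor $a$. For example,
$\Delta_j^{13}=1\otimes1\otimes x_j-x_j\otimes1\otimes1$. A
\emph{round} is a product $\Delta^{12}_i\Delta^{23}_j\Delta^{13}_k$
with arbitrary $i,j,k\in[N]$.

\begin{lemma}\label{lem_identities}
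  We have $C^c\subseteq\Id(B)$. Moreover, if
  $\Theta=\sum\eta_1\otimes\eta_2\otimes\eta_3$ is a product of $c$
  rounds, then $\sum\eta_1\,g\,\eta_2\,g'\,\eta_3\in\Id(B)$ for all
  $g,g'\in\cR$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem_structure}, $B/J$ is commutative. So $C$ evaluates
  into $J$, which proves the first assertion.

  For the second, take $e_1,\ldots,e_m$ as in that lemma, and
  substitute $x_j=\sum_a\lambda_{j,a}e_a+\rho_j$ with $\rho_j\in J$.
  Each of the $3c$ factors of $\Theta$ becomes the sum of a diagonal
  part and a radical part. Expand $\Theta$ accordingly. A summand that
  takes a radical part in every round contributes an element of
  $J^c=0$. Any other summand has a round consisting only of diagonal
  parts. This round equals
  \[
  \sum_{a,a',a''}(\lambda_{i,a'}-\lambda_{i,a})(\lambda_{j,a''}-\lambda_{j,a'})
  (\lambda_{k,a''}-\lambda_{k,a})\ e_a\otimes e_{a'}\otimes e_{a''}.
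  \]
  Only pairwise distinct $a,a',a''$ survive. Each such triple
  contributes an element of $Be_aBe_{a'}Be_{a''}B$, which is zero by
  Lemma~\ref{lem_structure}.
\end{proof}

We use ordered substitution into commutative polynomials, as in the
operator calculus of Feynman and Maslov. For a commutative monomial
$\mu$ in $x_1,\ldots,x_N$, let $\widehat\mu\in\cR$ be the word listing
its variables in nondecreasing order of index. Let
$X^{(1)},\ldots,X^{(r)}$ be commuting copies of the variables, which we
call \emph{slots}. For
$p=\sum\gamma\,\mu_1(X^{(1)})\cdots\mu_r(X^{(r)})$ with scalar
coefficients $\gamma$, and $w_0,\ldots,w_r\in\cR$, define the
\emph{bracket}
\[
\br{p;w_0,\ldots,w_r}=\sum\gamma\;w_0\,\widehat\mu_1\,w_1\,\widehat\mu_2\cdots\widehat\mu_r\,w_r\ \in\cR.
\]
Since the variables are listed by rows, $\cdet_n=\br{\det_n;1,1}$.

\begin{definition}
  The bracket above has \emph{type} $(r,k)$ if $w_a\in C^{k_a}$ for
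  some nonnegative integers with $k_0+\cdots+k_r=k$. It has
  \emph{size} at most $L$ if $p$ has an ABP of size at most $L$ and
  every $w_a$ has a circuit of size at most $L$.
\end{definition}

The \emph{divided difference} of $p$ in a variable $t$ is the
polynomial $(p|_{t=t'}-p|_{t=t''})/(t'-t'')$. It has an ABP at most
three times as large as one for $p$. Indeed, take two copies of the
ABP, with $t'$ in place of $t$ in the first and $t''$ in the second.
For each edge labelled $t$, add an edge labelled $1$ from its tail in
the first copy to its head in the second. Use the source of the first
copy and the sink of the second.

Let $\partial_i^{(a)}p$ be the polynomial obtained by replacing slot
$a$ with two consecutive slots $X',X''$ as follows. Rename $x^{(a)}_h$
as $x'_h$ for $h<i$ and as $x''_h$ for $h>i$. Then take the divided
difference in $x_i^{(a)}$, with new variables $x'_i,x''_i$. On a
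monomial $\mu$ in slot $a$, this gives the sum of $\mu'(X')\mu''(X'')$
over all factorizations
$\widehat\mu=\widehat{\mu'}\,x_i\,\widehat{\mu''}$ of the sorted word.

\begin{lemma}\label{lem_sort}
  For $1\leq a\leq r$ and $j\in[N]$, with $w=(w_0,\ldots,w_r)$,
  \begin{align}
    \br{x_j^{(a)}p;w}&=\br{p;\ldots,w_{a-1}x_j,w_a,\ldots}
    -\sum_{i<j}\br{\partial_i^{(a)}p;\ldots,w_{a-1},[x_j,x_i],w_a,\ldots},\label{eq_left}\\
    \br{x_j^{(a)}p;w}&=\br{p;\ldots,w_{a-1},x_jw_a,\ldots}
    -\sum_{i>j}\br{\partial_i^{(a)}p;\ldots,w_{a-1},[x_i,x_j],w_a,\ldots}.\label{eq_right}
  \end{align}
  If $\br{p;w}$ has type $(r,k)$, then the brackets in the two sums
  have type $(r+1,k+1)$.
\end{lemma}

\begin{proof}
  Move $x_j$ into its sorted position in $x_j\widehat\mu$, one letter
  at a time. This gives
  \[
  x_j\widehat\mu=\widehat{x_j\mu}+\sum_{i<j}\
  \sum_{\widehat\mu=\widehat{\mu'}x_i\widehat{\mu''}}
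  \widehat{\mu'}\,[x_j,x_i]\,\widehat{\mu''},
  \]
  and \eqref{eq_left} follows by linearity. Sorting $\widehat\mu x_j$
  gives \eqref{eq_right}.
\end{proof}

A subcircuit may make errors that later multiplication by commutators
will remove. To keep track of these, put
\[
I_\ell=\{h\in\cR:\ C^ahC^b\subseteq\Id(B)\text{ for all }a,b\geq0\text{ with }a+b=\ell\}.
\]
These are two-sided ideals, and they satisfy
\begin{equation}\label{eq_ideals}
I_0=\Id(B)\subseteq I_\ell,\qquad
C^aI_{\ell+a+b}C^b\subseteq I_\ell,\qquad
C^k\subseteq I_\ell\ \text{ if }k+\ell\geq c.
\end{equation}

\begin{lemma}\label{lem_brackets}
  Fix $r\geq1$ and $k,\ell\geq0$, and let $L\geq N$. Every bracket of
  type $(r,k)$ and size at most $L$ is congruent modulo $I_\ell$ to an
  element of $\cR$ that has a circuit of size polynomial in $L$. The
  polynomial depends only on $r,k,\ell$ and $c$.
\end{lemma}

\begin{proof}
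  We use downward induction on $k+\ell$, and for a given value of
  $k+\ell$, upward induction on $r$. If $k+\ell\geq c$, then the
  bracket lies in $C^k\subseteq I_\ell$ for every $r$, and we output
  $0$.

  \smallskip\noindent\emph{At most two slots.} By adding an unused slot
  we may assume $r=2$. The bracket is $w_0\br{p;1,w_1,1}w_2$, with
  $w_a\in C^{k_a}$ and $k_0+k_1+k_2=k$. Put $\ell'=\ell+k_0+k_2$. By
  \eqref{eq_ideals}, it suffices to compute $\br{p;1,w_1,1}$ modulo
  $I_{\ell'}$.

  For a vertex $\nu$ of the ABP for $p$, let $p_\nu$ be the sum over
  the paths from the source to $\nu$, and put
  $Q_\nu=\br{p_\nu;1,w_1,1}$. At the source, $Q_\nu=w_1$. At any other
  vertex, the value is a sum over the incoming edges. An edge out of
  $\nu$ with scalar label $\gamma$ contributes $\gamma Q_\nu$. By
  Lemma~\ref{lem_sort}, an edge out of $\nu$ with label $x_j^{(1)}$ or
  $x_j^{(2)}$ contributes $x_jQ_\nu$ or $Q_\nu x_j$ respectively, minus
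  at most $N$ brackets of type $(3,k_1+1)$ and size $O(L)$.

  There are at most $LN$ of these correction brackets. Since
  $(k_1+1)+\ell'=k+\ell+1$, the outer induction computes each of them
  modulo $I_{\ell'}$ in polynomial size. As $I_{\ell'}$ is an ideal,
  evaluating the recurrence in topological order computes every $Q_\nu$
  modulo $I_{\ell'}$, with $O(LN)$ further gates.

  \smallskip\noindent\emph{At least three slots.} Let the bracket be
  $\br{p;w}$. For a polynomial $f$ in $r$ slots and
  $\Theta=\sum\eta_1\otimes\eta_2\otimes\eta_3$, write
  \[
  \br{f}_\Theta=\sum\br{f;\,w_0\eta_1,\,w_1\eta_2,\,w_2\eta_3,\,w_3,\ldots,w_r}.
  \]
  Fix $1\leq a<b\leq3$. Replacing the variables $x_j^{(b)}$ by
  $x_j^{(a)}$ one at a time gives the telescoping sum
  \[
  f=f_0+\sum_{j=1}^N\bigl(x_j^{(b)}-x_j^{(a)}\bigr)f_j.
  \]
  Here $f_0$ does not involve slot $b$, and each $f_j$ with $j\geq1$ is
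  a divided difference of $f$ with some variables renamed. So all these
  polynomials have ABPs at most three times as large as one for $f$. By
  \eqref{eq_left},
  \begin{equation}\label{eq_taylor}
  \br{f}_\Theta=\br{f_0}_\Theta+\sum_{j=1}^N\br{f_j}_{\Theta\Delta_j^{ab}}
  +\bigl(\text{brackets of type }(r+1,k+1)\bigr).
  \end{equation}
  The last part has at most $2N^2$ signed brackets for each elementary
  tensor in $\Theta$. Since slot $b$ is unused in $f_0$, we can
  multiply together the two elements of $\cR$ on either side of it.
  Thus $\br{f_0}_\Theta$ is a sum of brackets of type $(r-1,k)$, one
  for each elementary tensor in $\Theta$.

  Start with $f=p$ and $\Theta=1\otimes1\otimes1$. Apply
  \eqref{eq_taylor}, then apply it to every term of the middle sum, and
  continue for $3c$ stages. Let the pair $ab$ run through $12,23,13$
  periodically. In the middle terms that remain at the end, $\Theta$ is
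  a product of $c$ rounds. These terms lie in $\Id(B)$, by
  Lemma~\ref{lem_identities} applied to each monomial with
  $g=\widehat\mu_1w_1$ and $g'=\widehat\mu_2w_2$.

  Every $\Theta$ that occurs is a signed sum of at most $2^{3c}$
  elementary tensors of words of length at most $3c$. So, modulo
  $\Id(B)$, we have written $\br{p;w}$ as a signed sum of $O(N^{3c+1})$
  brackets of size $O(L)$, each of type $(r-1,k)$ or $(r+1,k+1)$. The
  inner induction applies to the first kind and the outer induction to
  the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_upper}]
  The bracket $\br{\det_n;1,1}=\cdet_n$ has type $(1,0)$ and size
  $n^{O(1)}$. Apply Lemma~\ref{lem_brackets} with $\ell=0$.
\end{proof}

\section{Classification Results}

We now combine the upper and lower bounds.

\begin{theorem}\label{thm_fd}
  Let $A$ be a finite-dimensional algebra over an infinite field $\F$,
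  and let $B=A\otimes\K$.
  \begin{enumerate}
  \item If $B$ contains neither $U_3(\K)$ nor $M_2(\K)$, then $\cdet_n$
    has circuits of size $n^{O(1)}$ over $A$.
  \item If $B$ contains $U_3(\K)$, then circuits for $\cdet_n$ over $A$
    have size $2^{\Omega(n)}$. If in addition $B$ does not contain
    $M_2(\K)$, the same holds for $A$-circuits.
  \item If $B$ contains $M_2(\K)$, then $A$-circuits for $\cdet_n$ over
    $A$ have size $n^{\Omega(\psi(n))}$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  The first part is Theorem~\ref{thm_upper}. For the others, extend
  scalars, so that the circuit is correct over $B$. If $B$ contains
  $U_3(\K)$, then $\Id(B)\subseteq\Id(U_3(\K))$, and
  Theorem~\ref{thm_u3} gives the bound for circuits. If $B$ does not
  also contain $M_2(\K)$, then $B$ itself satisfies the hypothesis of
  that theorem, by Lemma~\ref{lem_structure}. Finally, if $B$ contains
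  $M_2(\K)$, map the constants of the circuit to a quotient $M_k(\K)$
  with $k\geq2$, and apply Theorem~\ref{thm_m2}.
\end{proof}

As in \cite{AS09}, let $CL_m$ be the even part of the real Clifford
algebra on $m$ generators. It has dimension $2^{m-1}$.

\begin{corollary}
  The Cayley determinant has circuits of polynomial size over
  $U_2(\F)$. It requires circuits of size $2^{\Omega(n)}$ over
  $U_k(\F)$ and $M_k(\F)$ for all $k\geq3$, and over $CL_m$ for all
  $m\geq5$.
\end{corollary}

\begin{proof}
  The algebra $U_2$ has dimension $3$, so it contains neither
  obstruction. The other algebras contain $U_3$ after extending
  scalars. For the Clifford algebras, this follows from
  $CL_5\subseteq CL_m$ and $CL_5\otimes\mathbb C\cong M_4(\mathbb C)$.
\end{proof}

To remove the assumption of finite dimension, we use the following
consequence of Kemer's structure theory \cite{K91}; see also
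\cite[Section~7.1]{GZ05}.

\begin{theorem}[Kemer]\label{thm_kemer}
  Let $A$ be an algebra over a field $\F$ of characteristic zero, with
  $\Id(A)\not\subseteq\Id(\Lambda)$. Then there is an algebra $B_0$,
  not necessarily unital and finite-dimensional over an algebraically
  closed extension of $\F$, that satisfies exactly the same identities
  without constant term over $\F$ as $A$.
\end{theorem}

\begin{theorem}\label{thm_all}
  Let $A$ be any unital algebra over a field $\F$ of characteristic
  zero. Then $\cdet_n$ has circuits of polynomial size over $A$ if and
  only if $\Id(A)$ is contained in none of
  \[
  \Id(U_3(\F)),\qquad\Id(M_2(\F)),\qquad\Id(\Lambda).
  \]
  The first containment forces size $2^{\Omega(n)}$, and each of the
  other two forces size $n^{\Omega(\psi(n))}$.
\end{theorem}

\begin{proof}
  If one of the containments holds, a circuit that is correct over $A$
  is correct over the corresponding algebra. Theorem~\ref{thm_u3} or
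  Theorem~\ref{thm_m2} then applies.

  Suppose none holds. Take $B_0$ from Theorem~\ref{thm_kemer}, defined
  over a field $\K'$, and adjoin a unit to get $B=\K'\oplus B_0$. We
  check that $\Id(B)=\Id(A)$. Clearly $\Id(B)\subseteq\Id(A)$. For
  $f\in\Id(A)$, expand
  \[
  f(x_1+t_1,\ldots,x_N+t_N)=\sum_\mu\mu(t)\,f_\mu(x),
  \]
  where $\mu$ runs over monomials in commuting scalar variables $t_i$.
  Since $A$ is unital and $\F$ is infinite, every $f_\mu$ lies in
  $\Id(A)$. Hence every $f_\mu$ has no constant term and vanishes on
  $B_0$, and so $f$ vanishes on $B$.

  It follows that $B$ contains neither $U_3(\K')$ nor $M_2(\K')$.
  Theorem~\ref{thm_upper} gives circuits of polynomial size over $B$,
  and these are also correct over $A$.
\end{proof}

\section{Discussion}

We have determined when the circuit complexity of the determinant is
polynomial, but we have not shown that it is exponential in all other
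cases. The most interesting remaining algebra is $M_2(\F)$. With
matrix constants, a circuit can extract any entry of an input $w$ as
the scalar matrix $\sum_iE_{ia}wE_{bi}$. So $M_2(\F)$-circuits have the
full power of commutative circuits, and an exponential bound in the
third part of Theorem~\ref{thm_fd} would be an exponential lower bound
for general commutative circuits. No such bound is known for an
explicit polynomial \cite{R26}. Is the problem easier when only scalar
constants are allowed? The same question is open for the Grassmann
algebra.

The constant in our exponent is extremely small. The proof of
Lemma~\ref{lem_split} needs a large $q$ to pay for the number of ways
in which the blocks can be shared among the three factors. Laplace
expansion gives circuits of size $O(n2^n)$, and it would be interesting
to find the true exponent over $U_3$.

Finally, over a finite field our lower bounds apply to circuits that
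remain correct over the algebraic closure. They say nothing about
circuits that are only required to compute the right function on a
finite ring such as $U_3(\F_2)$. Must these be large as well?

\end{document}
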